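\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\eps}{\epsilon}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bits}{\{0,1\}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\acc}{\operatorname{acc}}
\newcommand{\IC}{\operatorname{IC}}
\newcommand{\KL}{\operatorname{KL}}
\newcommand{\law}{\operatorname{law}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\Samp}{\operatorname{Samp}}

\title{Beating Nisan's Generator for\\ Polynomial-Width Permutation Branching Programs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
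\maketitle

\begin{abstract}
We construct an explicit pseudorandom generator with seed length $O(\log^2 n/\log\log n)$ for permutation branching programs of length $n$ and width $\poly(n)$ with an arbitrary set of accept states. The error can be as small as $2^{-(\log n)^{0.99}}$, and the seed length remains $o(\log^2 n)$ for every error $n^{-o(1)}$. Even for constant error, the best previous seed length for this class was the $O(\log^2 n)$ of Nisan's generator (Combinatorica '92), and no spectral analysis of the Impagliazzo--Nisan--Wigderson generator can do better (Hoza, Pyne, and Vadhan, Algorithmica '24). More generally, we obtain seed length $o(\log^2 n)$ for all polynomial-width ordered branching programs of information cost $n^{o(1)}$. Extending this to information cost $n^c$, for any constant $c>0$, would improve on Nisan's generator for all polynomial-width programs.

The generator is the iterated Nisan--Zuckerman construction, run with samplers whose error is far too large for the usual hybrid argument. We show that the errors of the $n$ steps do not add up. Each is charged to two quantities whose totals are independent of $n$: the variance of the acceptance probability, and the growth in the entropy of the state.
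\end{abstract}

\section{Introduction}\label{sec:intro}

This paper gives the first explicit pseudorandom generator with seed length $o(\log^2 n)$ for permutation branching programs of polynomial width. Such a program reads $n$ symbols from left to right, lets each symbol permute its $w$ states, and accepts if it ends in a designated set of states. (It is a walk on a layered regular digraph with consistently labelled edges. To fool it for every accept set is to reproduce the distribution of the walk's endpoint in total variation distance.) Our main result is the following.

\begin{theorem}[informal; see Theorem~\ref{thm:perm}]\label{thm:perm-intro}
There is an explicit pseudorandom generator with seed length
\[
O\!\left(\frac{\log^2 n}{\log\log n}\right)
\]
that fools every permutation branching program of length $n$ and width $\poly(n)$, with any set of accept states, to within error $\eps=2^{-(\log n)^{0.99}}$. For every $\eps=n^{-o(1)}$, the seed length is $o(\log^2 n)$.
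\end{theorem}

The best previous generator for this class was Nisan's~\cite{Nis92}, which has seed length $O(\log^2 n)$ and makes no use of the permutation property.

The improvement also applies at other widths. Cohen, Doron, and Goldgraber~\cite{CDG26} recently obtained seed length $O(\log n\cdot\log(w/\eps))$ for permutation programs of width $w$, through a spectral analysis of the generator of Impagliazzo, Nisan, and Wigderson (INW)~\cite{INW94}. Their bound matches a lower bound of Hoza, Pyne, and Vadhan~\cite{HPV24} for every analysis of INW that uses only spectral expansion. At constant error and for all $w\ge 2^{(\log\log n)^2}$, our seed length is
\[
O\!\left(\log w+\frac{\log n\cdot\log w}{\log\log w}\right),
\]
which passes below that barrier.

Our results have clear limits. The saving is a factor of $\log\log n$, while a random function achieves seed length $O(\log n)$. We do not improve on Nisan's generator for error $1/\poly(n)$, or for unrestricted programs of polynomial width. The rest of the introduction reviews earlier work, states our extension beyond permutation programs, and outlines the proof.

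\subsection{Generators for Space-Bounded Computation}

Ordered branching programs model the way a small-space algorithm uses its random bits. For length $n$ and width $\poly(n)$, the seed length $O(\log^2 n)$ of~\cite{Nis92} is still the best known. Nisan and Zuckerman~\cite{NZ96} did better for programs that are very short compared to their width. Armoni~\cite{Arm98} iterated their construction, and with the space-efficient extractors of~\cite{GUV09,KNW08} his generator saves a factor of about $\log(\log w/\log(n/\eps))$ over Nisan's. This factor is a constant when $w=\poly(n)$.

Algorithms that may inspect the program have advanced much further. Ahmadinejad, Kelner, Murtagh, Peebles, Sidford, and Vadhan~\cite{AKM20} estimated random walk probabilities on Eulerian digraphs in nearly logarithmic space, and a recent preprint~\cite{Ope26} gives a proof that $\mathrm{L}=\mathrm{BPL}$. Neither algorithm is a generator, and we use neither. A generator must choose its walks without seeing the graph, and the construction of optimal generators remains open.

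Permutation programs have been a main test case for this problem. Reingold, Trevisan, and Vadhan~\cite{RTV06} generated walks on consistently labelled digraphs that converge to the stationary distribution, although they need not resemble a random walk before it mixes. At constant width, seed length $O(\log n\cdot\log(1/\eps))$ was achieved in~\cite{KNP11,De11,Ste12}. Braverman, Rao, Raz, and Yehudayoff~\cite{BRRY14} obtained $O(\log n\cdot(\log(w/\eps)+\log\log n))$ for the larger class of regular programs, and~\cite{CDG26} removed the $\log\log n$ term for permutation programs. None of these bounds is below $\log^2 n$ when $w=n^{\Omega(1)}$.

Two earlier results do go below $\log^2 n$ at polynomial width, each by relaxing the problem. Building on the spectral approximation of~\cite{AKM20}, Hoza, Pyne, and Vadhan~\cite{HPV21} fooled permutation programs of any width with $k$ accept states using $O(\log n\cdot(\log(k/\eps)+\log\log n))$ bits. This helps only when $k=n^{o(1)}$. Pyne and Vadhan~\cite{PV21} allowed any accept set and achieved seed length $\widetilde O(\log^{3/2}n)$ with a \emph{weighted} generator, whose outputs carry signed coefficients and do not form a probability distribution (see also~\cite{CHLTW23}). Theorem~\ref{thm:perm-intro} needs neither relaxation.

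\subsection{Beyond Permutation Programs}

What our proof uses about a permutation program is that it cannot forget. The same argument applies to programs that forget only a little. Run a program $B$ on uniform symbols $Z_1,\dots,Z_n$, let $V_t$ be its state after $t$ steps, and define its \emph{information cost} as
\[
\IC(B)=\sum_{t=1}^n I(V_t;Z_t).
\]
The $t$th term measures how much the state alone reveals about the symbol just read. A permutation program has $\IC(B)\le\ln w$. A program with $k$ arbitrary layers, and permutations elsewhere, has $\IC(B)\le(k+1)\ln w$. Every program over the binary alphabet has $\IC(B)\le n$.

\begin{theorem}[informal; see Theorem~\ref{thm:ic}]\label{thm:ic-intro}
There is an explicit pseudorandom generator with seed length $o(\log^2 n)$ and error $n^{-o(1)}$ for all ordered branching programs of length $n$, width $\poly(n)$, and information cost $n^{o(1)}$. If the information cost and $1/\eps$ are both at most $2^{(\log n)^{0.99}}$, the seed length is $O(\log^2 n/\log\log n)$.
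\end{theorem}

This reaches the boundary of the general problem. By padding, seed length $o(\log^2 n)$ for information cost $n^c$ would give seed length $o(\log^2 n)$ for all programs of polynomial width (Proposition~\ref{prop:padding}). Programs with few non-permutation layers also play a role in the width-$3$ generator of Meka, Reingold, and Tal~\cite{MRT19}, and related information measures appear in streaming lower bounds~\cite{BGW20}.

\subsection{Samplers, Hellinger Distance, and Entropy}\label{sec:overview}

The construction follows~\cite{NZ96,Arm98}. Split the input into \emph{windows} of $K$ consecutive symbols. For each window, draw a \emph{source} $X$ that is $O(\log(nw))$ bits longer than one symbol, draw short seeds $Y_1,\dots,Y_K$, and give the program the symbols
\[
S(X,Y_1),\ \dots,\ S(X,Y_K).
\]
Here $S$ is a sampler with error $\delta$, whose seeds have length $d=O(\log(1/\delta)+\log\log(nw))$. Regarding $(X,Y_1,\dots,Y_K)$ as a single symbol, we get a program that is $K$ times shorter, and we recurse. The final seed length is $O((\log(nw)+Kd)\cdot\log n/\log K)$.

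The standard analysis loses $\delta$ at each of the $n$ steps. It therefore needs $d\ge\log n$, and at polynomial width no choice of $K$ beats $\log^2 n$. We show that one level of the recursion loses only $O(\delta K^2\log w)$, whatever the length of the program. We can then take $\delta=1/\poly(\log n)$ and $K$ about $\log n/\log\log n$.

Consider one step, from state $V$. Let $g_v(z)$ be the probability of eventual acceptance after reading $z$ in state $v$, and let $\widehat g_v(x)$ be the sampler's error on $g_v$ when the source is $x$. The step changes the acceptance probability by
\[
\sum_v\E\bigl[A_v(X)^2\,\widehat g_v(X)\bigr],\qquad\text{where } A_v(x)=\sqrt{\Pr[V=v\mid X=x]}.
\]
Write $c=\E A(X)$ and expand
\[
A_v^2=c_v^2+2c_v(A_v-c_v)+(A_v-c_v)^2.
\]
The first term contributes nothing if the sampler is unbiased. The second is controlled by spectral expansion. The third is controlled by the sampler's tail bound, and this is where the argument stops being spectral. Up to a negligible term, the error of the step is $O(\delta(\kappa^2+\sigma^2))$, where $\sigma^2$ is the average variance of $g_V$ and $\kappa^2=\E\|A(X)-c\|^2$ measures the dependence between state and source in Hellinger distance.

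Both quantities have small totals. The $\sigma^2$ are variances of the increments of a bounded process that is nearly a martingale, and a concave potential function absorbs them. For $\kappa^2$, we show that the state cannot acquire information about $X$ without also acquiring information about the fresh seeds $Y_j$. In a permutation program the latter permanently raises the entropy of the state, which never exceeds $\ln w$. The $\kappa^2$ therefore sum to $O(K^2\log w)$.

Several ingredients have precedents. Charging errors to a budget that is independent of the length is the idea of~\cite{BRRY14}, and bounding them by one forward and one backward quantity is common to~\cite{AKM20,HPV21,CHLTW23,CDG26}. Those works measure the budgets in $\ell_1$ or $\ell_2$ norms, which costs a factor $\poly(w)$ for a general accept set. Entropy costs only $\log w$. Raz and Reingold~\cite{RR99} also kept track of the entropy held by the state, in a generator that is given estimates of the state probabilities. Comparing Hellinger distance with information is standard in communication complexity~\cite{BJKS04}, and a similar trade between entropy increments and variance is used to study harmonic functions in~\cite{BDKY15}.

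\section{Preliminaries}\label{sec:prelim}

This section fixes notation and states the known results that we use.

\subsection{Notation}

We write $\log$ for the base-$2$ logarithm. Entropy $H$, mutual information $I$, and divergence $\KL$ are measured with natural logarithms. For a function $g$ on a finite set, $\E g$ and $\Var g$ refer to a uniform input. The norm $\|\cdot\|$ is Euclidean. For a random vector $A$, we put $\|A\|_{L^2}=(\E\|A\|^2)^{1/2}$ and $\Var(A)=\|A-\E A\|_{L^2}^2$.

\paragraph{Branching programs.}
An \emph{ordered branching program} $B$ of length $n$ and width $w$ over $\Sigma=\bits^\ell$ consists of functions $f_1,\dots,f_n\colon[w]\times\Sigma\to[w]$, a start state $v_0$, and a set of accept states. On input $z\in\Sigma^n$ it visits the states $v_t=f_t(v_{t-1},z_t)$, and $B(z)\in\bits$ indicates whether $v_n$ is an accept state. We write $\acc(B)=\E_zB(z)$. We call $B$ a \emph{permutation program} if every map $f_t(\cdot,z)$ is a bijection.

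\paragraph{Erasures.}
Given permutations $\pi_{t,z}$ of $[w]$, one for each layer $t$ and symbol $z$, we call step $t$ of a computation an \emph{erasure} if $v_t\ne\pi_{t,z_t}(v_{t-1})$. We say that $B$ \emph{has at most $R$ erasures} if the permutations can be chosen so that, on every input, at most $R$ steps are erasures. For a permutation program we always take $\pi_{t,z}=f_t(\cdot,z)$.

\paragraph{Generators.}
A function $G\colon\bits^s\to\Sigma^n$ \emph{$\eps$-fools} $B$ if $|\E_xB(G(x))-\acc(B)|\le\eps$. A family of generators is \emph{explicit} if one algorithm, given the parameters, a seed $x$, and an index $t$, computes the $t$th symbol of $G(x)$ in space $O(s)$.

\subsection{Entropy and Hellinger Distance}

For a distribution $\mu$ on $[w]$, let $\sqrt\mu\in\R^w$ be its entrywise square root.

\begin{proposition}\label{prop:hellinger}
For distributions $\mu,\nu$ on $[w]$, the quantity $\|\sqrt\mu-\sqrt\nu\|^2$ is at most $\|\mu-\nu\|_1$ and at most $\KL(\mu\|\nu)$.
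\end{proposition}
\begin{proof}
The first bound follows from $(\sqrt p-\sqrt q)^2\le|p-q|$. For the second, $-\ln u\ge1-u$ gives
\[
\KL(\mu\|\nu)=-2\sum_{v:\mu_v>0}\mu_v\ln\sqrt{\nu_v/\mu_v}\ \ge\ 2-2\sum_v\sqrt{\mu_v\nu_v}=\|\sqrt\mu-\sqrt\nu\|^2.\qedhere
\]
\end{proof}

We use Fano's inequality~\cite{CT06} in the following form. If $V\in[w]$ can be guessed from $W$ with error probability $q$, then for every $N\ge1$,
\begin{equation}\label{eq:fano}
H(V\mid W)\le q\ln(1/q)+q+q\ln w\le q\,(1+\ln(Nw))+1/N.
\end{equation}
The second inequality holds because $q\ln(1/(qN))\le1/N$.

\subsection{Expanders and Samplers}

\begin{lemma}[\cite{GG81}; see {\cite[Theorem~8.2]{HLW06}}]\label{lem:expander}
For every even $\ell\ge2$ and $\lambda\in(0,1/2]$ there are permutations $P_u$ of $\bits^\ell$, indexed by $u\in\bits^b$, such that every $h\colon\bits^\ell\to\R$ with $\E h=0$ satisfies
\[
\E_x\bigl(\E_u\,h(P_u(x))\bigr)^2\le\lambda^2\,\E h^2.
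\]
Here $b=O(\log(1/\lambda))$ does not depend on $\ell$, and $P_u(x)$ is computable in space $O(\ell+b)$.
\end{lemma}

These permutations are the walks of length $O(\log(1/\lambda))$ on the $8$-regular Gabber--Galil graph on $(\mathbb Z/2^{\ell/2}\mathbb Z)^2$. Its edges are given by eight affine bijections, and its nontrivial normalized eigenvalues have magnitude at most $5\sqrt2/8$.

\begin{lemma}[\cite{RVW01,GUV09,KNW08}, as stated in {\cite[Section~4.1]{CL20}}]\label{lem:sampler}
For every $b\ge1$ and $\eta,\gamma\in(0,1/4]$ there is a function $\Samp\colon\bits^a\times\bits^d\to\bits^b$ with
\[
a=b+O(\log(1/(\eta\gamma))),\qquad d=O(\log(1/\eta)+\log\log(1/\gamma)),
\]
such that every $g\colon\bits^b\to[0,1]$ satisfies
\[
\Pr_x\bigl[\,|\E_y\,g(\Samp(x,y))-\E g|>\eta\,\bigr]\le\gamma.
\]
It is computable in space $O(b+\log(1/(\eta\gamma)))$.
\end{lemma}

By translation, the guarantee holds for every $g$ whose values lie in an interval of length $1$.

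\section{Variance Samplers}\label{sec:samplers}

An ordinary sampler has additive error $\delta$ even on a function that is almost constant. We need guarantees that scale with the variance of the function. This section constructs such samplers and studies them when the source is correlated with the state of a program.

\subsection{Definition and Construction}

Fix $S\colon\bits^{\ell+a}\times\bits^d\to\bits^\ell$, and let $X$ and $Y$ be independent and uniform. For $g\colon\bits^\ell\to\R$, define
\[
\widehat g(x)=\E_Y\,g(S(x,Y))-\E g.
\]

\begin{definition}\label{def:vs}
The function $S$ is a \emph{$(\delta,\beta)$-variance sampler} if the following hold.
\begin{enumerate}
\item[(V1)] $S(X,Y)$ is uniform. In particular $\E\,\widehat g(X)=0$ for every $g$.
\item[(V2)] $\E\,\widehat g(X)^2\le\delta^2\Var g$ for every $g\colon\bits^\ell\to\R$.
\item[(V3)] $\Pr[\,|\widehat g(X)|>\delta\,]\le\beta\Var g$ for every $g\colon\bits^\ell\to[0,1]$.
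\end{enumerate}
\end{definition}

The construction uses a sampler to choose a step on an expander, as in~\cite{GW97,RVW01}, and follows it by a step on a second expander.

\begin{lemma}\label{lem:vs}
For every even $\ell\ge2$ and $\delta,\beta\in(0,1/4]$ there is a $(\delta,\beta)$-variance sampler with
\[
a=O(\log(1/(\beta\delta))),\qquad d=O(\log(1/\delta)+\log\log(1/\beta)).
\]
The numbers $a$ and $d$ are even and do not depend on $\ell$. The sampler is computable in space $O(\ell+a+d)$.
\end{lemma}
\begin{proof}
Apply Lemma~\ref{lem:expander} twice, to get permutations $(P_u)_{u\in\bits^b}$ with parameter $\lambda=\sqrt{\beta/8}$ and permutations $(Q_{y'})$ with parameter $\delta$. Let $\Samp$ be given by Lemma~\ref{lem:sampler} with output length $b$, error $\eta=\delta/2$, and failure probability $\gamma=\beta2^{-b-1}$. For $x_1\in\bits^\ell$, define
\[
S\bigl((x_1,x_2),(y,y')\bigr)=Q_{y'}\bigl(P_{\Samp(x_2,y)}(x_1)\bigr).
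\]
Since $b=O(\log(1/\beta))$, the bounds on $a$, $d$, and the space follow. Adding ignored bits makes $a$ and $d$ even.

Once $x_2,y,y'$ are fixed, $S$ is a permutation of $x_1$. This proves (V1).

Now fix $g$, and put $\sigma^2=\Var g$ and $h(x)=\E_{y'}\,g(Q_{y'}(x))-\E g$. Then $\E h=0$ and $\E h^2\le\delta^2\sigma^2$, and
\[
\widehat g(x_1,x_2)=\E_y\,h\bigl(P_{\Samp(x_2,y)}(x_1)\bigr).
\]
Jensen's inequality gives $\E\,\widehat g^{\,2}\le\E h^2$, which proves (V2).

For (V3), suppose $g$ takes values in $[0,1]$, so that $h$ takes values in an interval of length $1$. Call $x_1$ \emph{skewed} if $|\E_u\,h(P_u(x_1))|>\delta/2$. Call it \emph{active} if $|h(P_u(x_1))|>\delta$ for at least one $u$. Chebyshev's inequality, with a union bound over $u$ in the second case, gives
\[
\Pr[x_1\text{ is skewed}]\le\frac{4\lambda^2\,\E h^2}{\delta^2}\le\frac{\beta\sigma^2}{2},
\qquad
\Pr[x_1\text{ is active}]\le\frac{2^b\,\E h^2}{\delta^2}\le2^b\sigma^2.
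\]
If $x_1$ is not active, then $|\widehat g(x_1,x_2)|\le\delta$ for all $x_2$. If $x_1$ is not skewed, then $|\widehat g(x_1,x_2)|>\delta$ requires $\Samp$ to err by more than $\delta/2$ on the function $u\mapsto h(P_u(x_1))$, which has probability at most $\gamma$ over $x_2$. Hence
\[
\Pr[\,|\widehat g|>\delta\,]\le\beta\sigma^2/2+2^b\sigma^2\gamma=\beta\sigma^2.\qedhere
\]
\end{proof}

\subsection{Sampling from a Correlated Source}

For a random variable $V\in[w]$ that is jointly distributed with $X$, define $\kappa(V;X)\ge0$ by
\[
\kappa(V;X)^2=\Var\Bigl(\sqrt{\law(V\mid X)}\Bigr).
\]
Here $\law(V\mid X)$ is the conditional distribution of $V$, viewed as a random vector determined by $X$. If $V$ and $X$ are independent, then $\kappa(V;X)=0$.

\begin{lemma}\label{lem:step}
Let $S$ be a $(\delta,\beta)$-variance sampler. Let $V\in[w]$ be jointly distributed with a uniform source $X$, and let $Y$ be uniform and independent of $(V,X)$. For any functions $g_1,\dots,g_w\colon\bits^\ell\to[0,1]$,
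\[
\Bigl|\E\,g_V(S(X,Y))-\sum_v\Pr[V=v]\,\E g_v\Bigr|
\le2\delta\,\kappa(V;X)^2+\delta\sum_v\Pr[V=v]\Var g_v+\beta\sum_v\Var g_v.
\]
\end{lemma}
\begin{proof}
Let $A=\sqrt{\law(V\mid X)}$ and $c=\E A$. Write $\kappa=\kappa(V;X)$ and $\sigma^2=\sum_v\Pr[V=v]\Var g_v$. Since $Y$ is independent of $(V,X)$, the difference on the left equals
\[
\sum_v\E\bigl[A_v^2\,\widehat g_v(X)\bigr]
=\sum_vc_v^2\,\E\,\widehat g_v(X)
+2\sum_vc_v\,\E\bigl[(A_v-c_v)\,\widehat g_v(X)\bigr]
+\sum_v\E\bigl[(A_v-c_v)^2\,\widehat g_v(X)\bigr].
\]
The first sum vanishes by (V1).

For the second, note that $c_v^2\le\E A_v^2=\Pr[V=v]$. By (V2) and two applications of Cauchy--Schwarz, the second term has magnitude at most
\[
2\delta\sum_vc_v\sqrt{\Var(A_v)\,\Var g_v}\le2\delta\kappa\sigma\le\delta\kappa^2+\delta\sigma^2.
\]

For the third, both $|A_v-c_v|$ and $|\widehat g_v|$ are at most $1$. Splitting according to whether $|\widehat g_v(X)|>\delta$ and using (V3), we get
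\[
\E\bigl[(A_v-c_v)^2\,|\widehat g_v(X)|\bigr]\le\delta\Var(A_v)+\beta\Var g_v.
\]
Summing over $v$ bounds the third term by $\delta\kappa^2+\beta\sum_v\Var g_v$. Adding the bounds proves the lemma.
\end{proof}

The next lemma says that a function of the source can be close to a function of the sample only if it is nearly constant.

\begin{lemma}\label{lem:maxcorr}
Let $S$ be a $(\delta,\beta)$-variance sampler, let $X,Y$ be independent and uniform, and let $Z=S(X,Y)$. For all $\R^w$-valued functions $F$ and $A$,
\[
(1-\delta^2)\Var(A(X))\le\E\|F(Z)-A(X)\|^2.
\]
\end{lemma}
\begin{proof}
Subtracting the means of $F(Z)$ and $A(X)$ leaves the left side unchanged and cannot increase the right side. So assume both means are zero, and put $\rho=\|F(Z)\|_{L^2}$ and $\kappa=\|A(X)\|_{L^2}$. By (V1) and (V2), applied to each coordinate of $F$,
\[
\E\langle F(Z),A(X)\rangle=\E\langle\widehat F(X),A(X)\rangle\le\delta\rho\kappa.
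\]
Therefore $\E\|F(Z)-A(X)\|^2\ge\rho^2+\kappa^2-2\delta\rho\kappa=(\rho-\delta\kappa)^2+(1-\delta^2)\kappa^2$.
\end{proof}

\section{Shortening a Program by a Factor of $K$}\label{sec:level}

We now analyze one level of the recursion.

\begin{definition}\label{def:window}
Let $B$ be a program over $\bits^\ell$ whose length $N$ is a multiple of $K$, and let $S\colon\bits^{\ell+a}\times\bits^d\to\bits^\ell$. The \emph{window program} $B^S$ has length $N/K$, alphabet $\bits^{\ell+a+Kd}$, and the same states, start state, and accept states as $B$. On the symbol $(x,y_1,\dots,y_K)$, its $i$th layer runs layers $(i-1)K+1,\dots,iK$ of $B$ on the symbols $S(x,y_1),\dots,S(x,y_K)$.
\end{definition}

If $B$ is a permutation program, so is $B^S$. If $B$ has at most $R$ erasures, so does $B^S$. To see this, assign to each layer and symbol of $B^S$ the composition of the $K$ corresponding permutations for $B$. A step of $B^S$ can then be an erasure only if one of its $K$ constituent steps is.

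\begin{theorem}\label{thm:level}
Let $S$ be a $(\delta,\beta)$-variance sampler, where $\delta\le1/2$ and $K\delta^2\le1/2$. Let $B$ have width $w$ and length $N$, a multiple of $K$. Then
\[
|\acc(B^S)-\acc(B)|\le\delta\,(1+4K^2\Lambda)+\beta\,\Gamma
\]
in each of the following cases:
\begin{enumerate}
\item $B$ is a permutation program, $\Lambda=\ln w$, and $\Gamma=w$.
\item $B$ has at most $R$ erasures, $\Lambda=2(R+1)(3+\ln(Nw))$, and $\Gamma=Nw$.
\end{enumerate}
\end{theorem}

For the rest of this section, run $B^S$ on a uniform input and follow the underlying computation of $B$. For $t\in[N]$, let $X_t$ be the source of the window containing $t$, let $Y_t$ be the seed used at step $t$, and let $Z_t=S(X_t,Y_t)$. Thus $X_t$ is the same random variable throughout a window. Let $V_0=v_0$ and $V_t=f_t(V_{t-1},Z_t)$. We will use two independence properties.
\begin{enumerate}
\item[(I1)] The seed $Y_t$ is uniform and independent of $(X_t,V_{t-1})$.
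\item[(I2)] If $t$ is the first step of a window, then $X_t$ is independent of $V_{t-1}$.
\end{enumerate}
Theorem~\ref{thm:level} is the combination of Lemmas~\ref{lem:error} and~\ref{lem:entropy} below.

\subsection{Bounding the Error by the Dependence}

\begin{lemma}\label{lem:error}
In both cases of Theorem~\ref{thm:level},
\[
|\acc(B^S)-\acc(B)|\le\delta+2\delta\sum_{t=1}^N\kappa(V_{t-1};X_t)^2+\beta\,\Gamma.
\]
\end{lemma}
\begin{proof}
Let $p_t(v)$ be the probability that $B$ accepts if it is in state $v$ after $t$ steps and the remaining symbols are uniform. Then $p_{t-1}(v)=\E_z\,p_t(f_t(v,z))$. Put $\sigma_{t,v}^2=\Var_z\,p_t(f_t(v,z))$. We claim that
\begin{equation}\label{eq:gamma}
\sum_{t,v}\sigma_{t,v}^2\le\Gamma.
\end{equation}
In the second case this holds because each term is at most $1$. For a permutation program,
\[
\sum_v\sigma_{t,v}^2=\E_z\sum_vp_t(f_t(v,z))^2-\sum_vp_{t-1}(v)^2=\|p_t\|^2-\|p_{t-1}\|^2,
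\]
so the sum over $t$ telescopes to at most $\|p_N\|^2\le w$.

Define the potential $\phi(p)=p-\delta p^2$. Since $\delta\le1/2$, it maps $[0,1]$ into $[0,1]$ and is $1$-Lipschitz there. Fix $t$ and let $g_v(z)=\phi(p_t(f_t(v,z)))$. Then
\[
\E g_v=\phi(p_{t-1}(v))-\delta\sigma_{t,v}^2,\qquad\Var g_v\le\sigma_{t,v}^2.
\]
By (I1), we may apply Lemma~\ref{lem:step} to $V_{t-1},X_t,Y_t$. The term $-\delta\sigma_{t,v}^2$ in $\E g_v$ cancels the middle term of that lemma, and we obtain
\[
\E\,\phi(p_t(V_t))\le\E\,\phi(p_{t-1}(V_{t-1}))+2\delta\,\kappa(V_{t-1};X_t)^2+\beta\sum_v\sigma_{t,v}^2.
\]
Sum over $t$. We have $\phi(p_0(v_0))\le\acc(B)$ and $\E\,\phi(p_N(V_N))=(1-\delta)\acc(B^S)\ge\acc(B^S)-\delta$. With~\eqref{eq:gamma}, this gives the required upper bound on $\acc(B^S)-\acc(B)$. Complementing the accept set does not change the variables $V_t$ and gives the bound on $\acc(B)-\acc(B^S)$.
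\end{proof}

\subsection{Bounding the Dependence by the Entropy}

\begin{lemma}\label{lem:entropy}
In both cases of Theorem~\ref{thm:level},
\[
\sum_{t=1}^N\kappa(V_{t-1};X_t)^2\le2K^2\Lambda.
\]
\end{lemma}
\begin{proof}
Let $\Pi_{t,z}$ be the permutation matrix that moves coordinate $v$ to coordinate $\pi_{t,z}(v)$. Define
\[
A_t^-=\sqrt{\law(V_{t-1}\mid X_t)},\qquad
A_t^+=\sqrt{\law(V_t\mid X_t)},\qquad
e_t=\|\Pi_{t,Z_t}A_t^--A_t^+\|_{L^2}.
\]
By definition, $\kappa(V_{t-1};X_t)^2=\Var(A_t^-)$. We first bound these variances in terms of the $e_t$, and then bound the $e_t$ by entropy increments.

\paragraph{Step 1: $\sum_t\Var(A_t^-)\le2K^2\sum_te_t^2$.}
Fix $t$ and let $c=\E A_t^-$. Apply Lemma~\ref{lem:maxcorr} to the function $F(z)=\Pi_{t,z}\,c$ and to $A_t^+$, which is a function of $X_t$. Since permutation matrices are isometries,
\begin{equation}\label{eq:recurrence}
\sqrt{(1-\delta^2)\Var(A_t^+)}\le\|\Pi_{t,Z_t}\,c-A_t^+\|_{L^2}\le\sqrt{\Var(A_t^-)}+e_t.
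\end{equation}
Now fix a window $W$. At its first step, $\Var(A_t^-)=0$ by (I2). If $t$ and $t+1$ both lie in $W$, then $A_{t+1}^-=A_t^+$. Iterating~\eqref{eq:recurrence} shows that, for every $t\in W$,
\[
\Var(A_t^-)\le(1-\delta^2)^{-K}\Bigl(\sum_{j\in W}e_j\Bigr)^2\le2K\sum_{j\in W}e_j^2.
\]
The last inequality uses Cauchy--Schwarz and $(1-\delta^2)^K\ge1-K\delta^2\ge1/2$. Summing over the $K$ steps of $W$, and then over windows, completes Step~1.

\paragraph{Step 2: $\sum_te_t^2\le\Lambda$.}
Let $\Delta_t=H(V_t\mid X_t)-H(V_{t-1}\mid X_t)$. For the window $W=\{i+1,\dots,i+K\}$ with source $X$, property (I2) gives
\[
\sum_{t\in W}\Delta_t=H(V_{i+K}\mid X)-H(V_i\mid X)\le H(V_{i+K})-H(V_i).
\]
Summing over windows, we get
\begin{equation}\label{eq:budget}
\sum_{t=1}^N\Delta_t\le H(V_N)\le\ln w.
\end{equation}
Let $C_t=\sqrt{\law(V_t\mid X_t,Y_t)}$. By Proposition~\ref{prop:hellinger},
\[
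\E\|C_t-A_t^+\|^2\le\E\KL\bigl(\law(V_t\mid X_t,Y_t)\,\big\|\,\law(V_t\mid X_t)\bigr)=H(V_t\mid X_t)-H(V_t\mid X_t,Y_t).
\]
The state $V_t$ is a function of $(V_{t-1},X_t,Y_t)$. So (I1) and the chain rule give
\[
H(V_{t-1}\mid X_t)=H(V_{t-1}\mid X_t,Y_t)=H(V_t\mid X_t,Y_t)+H(V_{t-1}\mid V_t,X_t,Y_t).
\]
Combining the last two displays,
\begin{equation}\label{eq:absorb}
\E\|C_t-A_t^+\|^2\le\Delta_t+H(V_{t-1}\mid V_t,X_t,Y_t).
\end{equation}
Also by (I1), the vector $\Pi_{t,Z_t}A_t^-$ is the square root of the law of $\pi_{t,Z_t}(V_{t-1})$ given $(X_t,Y_t)$.

If $B$ is a permutation program, then $C_t=\Pi_{t,Z_t}A_t^-$ and the conditional entropy in~\eqref{eq:absorb} is zero. Hence $e_t^2\le\Delta_t$, and~\eqref{eq:budget} gives $\sum_te_t^2\le\ln w=\Lambda$.

Suppose instead that $B$ has at most $R$ erasures. Let $q_t$ be the probability that step $t$ is an erasure, so that $\sum_tq_t\le R$. The variables $V_t$ and $\pi_{t,Z_t}(V_{t-1})$ differ with probability $q_t$. Their laws given $(X_t,Y_t)$ therefore have expected $\ell_1$ distance at most $2q_t$, and Proposition~\ref{prop:hellinger} gives
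\[
\E\|\Pi_{t,Z_t}A_t^--C_t\|^2\le2q_t.
\]
Moreover, the guess $\pi_{t,Z_t}^{-1}(V_t)$ for $V_{t-1}$ is wrong with probability $q_t$, so~\eqref{eq:fano} bounds the conditional entropy in~\eqref{eq:absorb}. Using $\|u+u'\|^2\le2\|u\|^2+2\|u'\|^2$, we obtain
\[
e_t^2\le4q_t+2\Delta_t+2q_t(1+\ln(Nw))+2/N.
\]
By~\eqref{eq:budget}, $\sum_te_t^2\le2R\,(3+\ln(Nw))+2\ln w+2\le\Lambda$. This completes Step~2 and the proof.
\end{proof}

\section{Space-Efficient Generator for Permutation Programs}\label{sec:generator}

Iterating Theorem~\ref{thm:level} gives our main result.

\begin{theorem}\label{thm:perm}
Let $n,w\ge2$, $\ell\ge1$, and $\eps\in(0,1/2]$. Put
\[
D=\log\frac{\log(nw)}{\eps},\qquad m=\log w+D.
\]
There is an explicit generator that $\eps$-fools every permutation program of length $n$ and width $w$ over $\bits^\ell$, with seed length
\begin{equation}\label{eq:seed}
\ell+O\!\left(m+\frac{m\log n}{\log(1+m/D)}\right).
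\end{equation}
\end{theorem}

For Theorem~\ref{thm:perm-intro}, take $\ell=1$ and $w=n^c$ for a constant $c\ge1$. (Narrower programs can be given unused states.) If $\eps=n^{-o(1)}$, then $m=\Theta(\log n)$ and $m/D\to\infty$, so~\eqref{eq:seed} is $o(\log^2n)$. If $\eps\ge2^{-(\log n)^{0.99}}$, then $m/D=\Omega((\log n)^{0.01})$, so~\eqref{eq:seed} is $O(\log^2n/\log\log n)$. For constant $\eps$ and $\log w\ge(\log\log n)^2$, we have $D=O(\sqrt{\log w})$, which gives the bound for general width stated in the introduction.

\subsection{The Generator}\label{sec:construction}

The construction has integer parameters $K\ge2$ and $L\ge1$, and real parameters $\delta,\beta\in(0,1/4]$. Let $a,d$ be as in Lemma~\ref{lem:vs}. Let $\ell_0\in\{\ell,\ell+1\}$ be even, and put $\ell_i=\ell_0+i(a+Kd)$. For each $i\in[L]$, let
\[
S_i\colon\bits^{\ell_{i-1}+a}\times\bits^d\to\bits^{\ell_{i-1}}
\]
be the $(\delta,\beta)$-variance sampler of Lemma~\ref{lem:vs}. Define $G_i\colon\bits^{\ell_i}\to(\bits^{\ell_0})^{K^i}$ by $G_0(z)=z$ and
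\[
G_i(x,y_1,\dots,y_K)=\bigl(G_{i-1}(S_i(x,y_1)),\ \dots,\ G_{i-1}(S_i(x,y_K))\bigr).
\]
For $n\le K^L$, the generator $G$ outputs the first $\ell$ bits of each of the first $n$ symbols of $G_L$.

\begin{lemma}\label{lem:iterate}
Suppose $K\delta^2\le1/2$. The generator $G$ has seed length $s\le\ell+1+L(a+Kd)$, and each of its symbols is computable in space $O(s)$. It fools programs of length $n$ and width $w$ in either class of Theorem~\ref{thm:level} with error at most
\[
L\,\bigl(\delta\,(1+4K^2\Lambda)+\beta\,\Gamma\bigr),
\]
where $\Lambda$ and $\Gamma$ are evaluated at $N=K^L$.
\end{lemma}
\begin{proof}
Extend the program $B$ to a program $B_0$ of length $K^L$ over $\bits^{\ell_0}$, by appending identity layers and ignoring any extra bit. This preserves its class and its acceptance probability. Let $B_i=(B_{i-1})^{S_i}$. Every $B_i$ lies in the same class as $B$ and has length at most $K^L$, so Theorem~\ref{thm:level} bounds each $|\acc(B_i)-\acc(B_{i-1})|$ by $\delta(1+4K^2\Lambda)+\beta\Gamma$. By induction on $i$, running $B_i$ on an input is the same as running $B_0$ on the result of applying $G_i$ to each symbol. In particular $\acc(B_L)=\E_xB(G(x))$, and the error bound follows.

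To compute the $t$th symbol, write $t-1$ in base $K$ with digits $j_L,\dots,j_1$, and copy the seed into a register. For $i=L,\dots,1$, parse the register as $(x,y_1,\dots,y_K)$ and overwrite it with $S_i(x,y_{j_i+1})$. Each evaluation takes space $O(s)$, which is then reused. The digits also fit in this space, since $s\ge LK$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:perm}}

\begin{proof}
Note that $m>D\ge2$. With $\Lambda=\ln w$ and $\Gamma=w$, set
\begin{equation}\label{eq:params}
K=\lceil m/D\rceil,\qquad
L=\lceil\log n/\log K\rceil,\qquad
\delta=\frac{\eps}{2L(1+4K^2\Lambda)},\qquad
\beta=\frac{\eps}{2L\Gamma}.
\end{equation}
Then $K\ge2$, $K^L\ge n$, $\delta,\beta\le1/4$, and $K\delta^2\le1/2$. By Lemma~\ref{lem:iterate}, the error is at most $\eps$.

We have $\log m=O(D)$, $K\le m$, $\Lambda\le m$, and $L\le\lceil\log n\rceil$. Consequently
\begin{equation}\label{eq:sizes}
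\log(1/\delta)=O(D),\qquad\log(1/\beta)=O(m),\qquad\log\log(1/\beta)=O(D).
\end{equation}
Lemma~\ref{lem:vs} now gives $a=O(m)$ and $d=O(D)$. Since $KD\le2m$, each level adds $a+Kd=O(m)$ bits. Finally, $K^2\ge K+1\ge1+m/D$, so $L\le1+2\log n/\log(1+m/D)$. This gives~\eqref{eq:seed}.

To compute the parameters, the algorithm may replace $D$, $m$, and $\Lambda$ by integer upper bounds within constant factors, keeping $m>D$, and round $\delta$ and $\beta$ down to powers of two. This affects only the constants.
\end{proof}

\subsection{Random Walks and Group Products}

A $2^\ell$-regular digraph is \emph{consistently labelled} if its edges carry labels in $\bits^\ell$ and the edges with any one label form a permutation of the vertices.

\begin{corollary}\label{cor:walks}
Let $M\ge4$, $k\le\poly(M)$, and $\eps=2^{-(\log M)^{0.99}}$.
\begin{enumerate}
\item There is an explicit generator of $k$ labels from $\ell+O(\log^2M/\log\log M)$ random bits with the following property. In every consistently labelled $2^\ell$-regular digraph on at most $M$ vertices, from every start vertex and for every $t\le k$, the vertex reached after $t$ generated steps is $\eps$-close in total variation distance to the endpoint of a $t$-step random walk.
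\item There is an explicit generator of bits $x_1,\dots,x_k$ from $O(\log^2M/\log\log M)$ random bits with the following property. For all elements $g_1,\dots,g_k$ of every group of order at most $M$, the product $g_1^{x_1}\cdots g_k^{x_k}$ is $\eps$-close in total variation distance to its distribution under uniform bits.
\end{enumerate}
\end{corollary}
\begin{proof}
Both processes are permutation programs of width at most $M$. In the first, we replace the layers after time $t$ by identity layers. Apply Theorem~\ref{thm:perm} with $w=M$ and length $\max\{k,2\}$, and let the accept set range over all sets of states.
\end{proof}

\section{Programs of Small Information Cost}\label{sec:ic}

We now remove the assumption that the layers are permutations. In this section $Z_1,\dots,Z_n$ are independent uniform symbols, $V_0,\dots,V_n$ are the resulting states of $B$, and $\IC(B)=\sum_tI(V_t;Z_t)$.

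\begin{theorem}\label{thm:ic}
Let $n,w\ge2$, $\ell\ge1$, $r\ge1$, and $\eps\in(0,1/2]$. Put
\[
D=\log\frac{r\log(nw)}{\eps},\qquad m=\log(nw)+D.
\]
There is an explicit generator that $\eps$-fools every ordered branching program $B$ of length $n$ and width $w$ over $\bits^\ell$ with $\IC(B)\le r$, with seed length
\[
\ell+O\!\left(m+\frac{m\log n}{\log(1+m/D)}\right).
\]
\end{theorem}

Theorem~\ref{thm:ic-intro} follows by the calculation given after Theorem~\ref{thm:perm}. To prove Theorem~\ref{thm:ic}, we first relate information cost to erasures.

\begin{lemma}\label{lem:ic}
Every program $B$ satisfies
\begin{equation}\label{eq:ic}
\IC(B)=H(V_n)+\sum_{t=1}^nH(V_{t-1}\mid V_t,Z_t).
\end{equation}
Moreover, there are permutations $\pi_{t,z}$ for which the expected number of erasures on a uniform input is at most $\IC(B)$.
\end{lemma}
\begin{proof}
The symbol $Z_t$ is independent of $V_{t-1}$, and $V_t$ is a function of the two. Hence
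\[
H(V_{t-1})=H(V_t\mid Z_t)+H(V_{t-1}\mid V_t,Z_t)=H(V_t)-I(V_t;Z_t)+H(V_{t-1}\mid V_t,Z_t).
\]
Summing over $t$ and using $H(V_0)=0$ gives~\eqref{eq:ic}.

For each $t$, $z$, and $v$ with $\Pr[V_t=v,\,Z_t=z]>0$, let $u(t,z,v)$ be a most likely value of $V_{t-1}$ given this event. Since $f_t(u(t,z,v),z)=v$, the assignment $u(t,z,v)\mapsto v$ is a partial bijection for fixed $t$ and $z$. Extend it to a permutation $\pi_{t,z}$.

Step $t$ can be an erasure only if $V_{t-1}\ne u(t,Z_t,V_t)$. A distribution whose largest probability is $p$ has entropy at least $\ln(1/p)\ge1-p$. So step $t$ is an erasure with probability at most $H(V_{t-1}\mid V_t,Z_t)$. Summing over $t$ and using~\eqref{eq:ic} proves the second claim.
\end{proof}

Each term on the right of~\eqref{eq:ic} is at most $\ln w$, and the term for a permutation layer is zero. This justifies the bound $\IC(B)\le(k+1)\ln w$ for programs with $k$ non-permutation layers.

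\begin{proof}[Proof of Theorem~\ref{thm:ic}]
Let $R=\lceil2r/\eps\rceil$ and $w'=w(R+1)$. We first construct a generator $G$ that $(\eps/2)$-fools all programs of length $n$ and width $w'$ with at most $R$ erasures.

Choose $K$ and $L$ as in~\eqref{eq:params}, with the present values of $m$ and $D$, and put $N=K^L\le nK$. Choose $\delta$ and $\beta$ as in~\eqref{eq:params}, with $\eps/2$ in place of $\eps$ and with
\[
\Lambda=2(R+1)(3+\ln(Nw')),\qquad\Gamma=Nw'.
\]
By Lemma~\ref{lem:iterate}, the error is at most $\eps/2$. We have $\log R=O(D)$, $\log m=O(D)$, and $\log(Nw')=O(m)$. Thus~\eqref{eq:sizes} holds again, and the seed length is bounded as in the proof of Theorem~\ref{thm:perm}.

Now let $\IC(B)\le r$, and take the permutations $\pi_{t,z}$ of Lemma~\ref{lem:ic}. Define a program $B'$ with states $(v,c)\in[w]\times\{0,\dots,R\}$ and start state $(v_0,0)$. On reading $z$ at step $t$, it moves from $(v,c)$ to
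\[
\begin{cases}
(f_t(v,z),\,c+1)&\text{if }c<R\text{ and }f_t(v,z)\ne\pi_{t,z}(v),\\
(\pi_{t,z}(v),\,c)&\text{otherwise.}
\end{cases}
\]
It accepts in state $(v,c)$ if $v$ is an accept state of $B$ and $c<R$.

With respect to the permutations $(v,c)\mapsto(\pi_{t,z}(v),c)$, every erasure of $B'$ increases the counter. So $B'$ has at most $R$ erasures, and $G$ fools it with error $\eps/2$. Furthermore, $B'$ agrees with $B$ on inputs where $B$ makes fewer than $R$ erasures, and it rejects all other inputs. By Markov's inequality, the latter have probability at most $r/R\le\eps/2$ under the uniform distribution. Therefore
\[
\E_xB(G(x))\ge\E_xB'(G(x))\ge\acc(B')-\eps/2\ge\acc(B)-\eps.
\]
The complement of $B$ has the same information cost, which gives the opposite inequality.
\end{proof}

Finally, we record why polynomial information cost already contains the general problem.

\begin{proposition}\label{prop:padding}
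Fix constants $c\in(0,1]$ and $\eps>0$. Suppose there is an explicit generator with seed length $o(\log^2n)$ that $\eps$-fools the binary programs of length $n$, width $n$, and information cost at most $n^c$. Then there is one with seed length $o(\log^2n)$ that $\eps$-fools all binary programs of length $n$ and width $n$.
\end{proposition}
\begin{proof}
Given a program of length and width $n$, pad it to length and width $n'=n^{\lceil1/c\rceil}$ with identity layers and unused states. Each original layer contributes at most $\ln2$ to the information cost, and each identity layer contributes zero. The cost is therefore at most $n\le(n')^c$. Use the first $n$ bits of the generator for size $n'$, whose seed length is $o(\log^2n')=o(\log^2n)$.
\end{proof}

\begin{thebibliography}{CHLTW23}
\small

\bibitem[AKM+20]{AKM20}
A.~Ahmadinejad, J.~Kelner, J.~Murtagh, J.~Peebles, A.~Sidford, and S.~Vadhan.
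High-precision estimation of random walks in small space. In \emph{FOCS}, 2020.

\bibitem[Arm98]{Arm98}
R.~Armoni. On the derandomization of space-bounded computations. In \emph{RANDOM}, 1998.

\bibitem[BDKY15]{BDKY15}
I.~Benjamini, H.~Duminil-Copin, G.~Kozma, and A.~Yadin.
Disorder, entropy and harmonic functions. \emph{Annals of Probability}, 43(5), 2015.

\bibitem[BGW20]{BGW20}
M.~Braverman, S.~Garg, and D.~Woodruff. The coin problem with applications to data streams. In \emph{FOCS}, 2020.

\bibitem[BJKS04]{BJKS04}
Z.~Bar-Yossef, T.~S. Jayram, R.~Kumar, and D.~Sivakumar.
An information statistics approach to data stream and communication complexity. \emph{JCSS}, 68(4), 2004.

\bibitem[BRRY14]{BRRY14}
M.~Braverman, A.~Rao, R.~Raz, and A.~Yehudayoff.
Pseudorandom generators for regular branching programs. \emph{SIAM Journal on Computing}, 43(3), 2014.

\bibitem[CDG26]{CDG26}
G.~Cohen, D.~Doron, and N.~Goldgraber.
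A forward--backward weight analysis of INW for permutation branching programs. arXiv:2607.18168; ECCC TR26-123, 2026.

\bibitem[CHLTW23]{CHLTW23}
L.~Chen, W.~Hoza, X.~Lyu, A.~Tal, and H.~Wu.
Weighted pseudorandom generators via inverse analysis of random walks and shortcutting. In \emph{FOCS}, 2023.

\bibitem[CL20]{CL20}
E.~Chattopadhyay and J.-J. Liao.
Optimal error pseudodistributions for read-once branching programs. In \emph{CCC}, 2020. arXiv:2002.07208.

\bibitem[CT06]{CT06}
T.~Cover and J.~Thomas. \emph{Elements of Information Theory}, 2nd edition. Wiley, 2006.

\bibitem[De11]{De11}
A.~De. Pseudorandomness for permutation and regular branching programs. In \emph{CCC}, 2011.

\bibitem[GG81]{GG81}
O.~Gabber and Z.~Galil. Explicit constructions of linear-sized superconcentrators. \emph{JCSS}, 22(3), 1981.

\bibitem[GUV09]{GUV09}
V.~Guruswami, C.~Umans, and S.~Vadhan.
Unbalanced expanders and randomness extractors from Parvaresh--Vardy codes. \emph{Journal of the ACM}, 56(4), 2009.

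\bibitem[GW97]{GW97}
O.~Goldreich and A.~Wigderson.
Tiny families of functions with random properties: a quality-size trade-off for hashing. \emph{Random Structures \& Algorithms}, 11(4), 1997.

\bibitem[HLW06]{HLW06}
S.~Hoory, N.~Linial, and A.~Wigderson. Expander graphs and their applications. \emph{Bulletin of the AMS}, 43(4), 2006.

\bibitem[HPV21]{HPV21}
W.~Hoza, E.~Pyne, and S.~Vadhan.
Pseudorandom generators for unbounded-width permutation branching programs. In \emph{ITCS}, 2021.

\bibitem[HPV24]{HPV24}
W.~Hoza, E.~Pyne, and S.~Vadhan.
Limitations of the Impagliazzo--Nisan--Wigderson pseudorandom generator against permutation branching programs. \emph{Algorithmica}, 2024.

\bibitem[INW94]{INW94}
R.~Impagliazzo, N.~Nisan, and A.~Wigderson. Pseudorandomness for network algorithms. In \emph{STOC}, 1994.

\bibitem[KNP11]{KNP11}
M.~Kouck\'y, P.~Nimbhorkar, and P.~Pudl\'ak. Pseudorandom generators for group products. In \emph{STOC}, 2011.

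\bibitem[KNW08]{KNW08}
D.~Kane, J.~Nelson, and D.~Woodruff. Revisiting norm estimation in data streams. arXiv:0811.3648, 2008.

\bibitem[MRT19]{MRT19}
R.~Meka, O.~Reingold, and A.~Tal. Pseudorandom generators for width-3 branching programs. In \emph{STOC}, 2019.

\bibitem[Nis92]{Nis92}
N.~Nisan. Pseudorandom generators for space-bounded computation. \emph{Combinatorica}, 12(4), 1992.

\bibitem[NZ96]{NZ96}
N.~Nisan and D.~Zuckerman. Randomness is linear in space. \emph{JCSS}, 52(1), 1996.

\bibitem[Ope26]{Ope26}
OpenAI. Exact derandomization of logarithmic space: $\mathrm L=\mathrm{RL}=\mathrm{BPL}$. Preprint, \url{github.com/openai/math}, September 2026.

\bibitem[PV21]{PV21}
E.~Pyne and S.~Vadhan. Pseudodistributions that beat all pseudorandom generators. In \emph{CCC}, 2021. Journal version: \emph{Theory of Computing}, 22(3), 2026.

\bibitem[RR99]{RR99}
R.~Raz and O.~Reingold. On recycling the randomness of states in space bounded computation. In \emph{STOC}, 1999.

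\bibitem[RTV06]{RTV06}
O.~Reingold, L.~Trevisan, and S.~Vadhan. Pseudorandom walks on regular digraphs and the RL vs.\ L problem. In \emph{STOC}, 2006.

\bibitem[RVW01]{RVW01}
O.~Reingold, S.~Vadhan, and A.~Wigderson.
Entropy waves, the zig-zag graph product, and new constant-degree expanders and extractors. ECCC TR01-018, 2001.

\bibitem[Ste12]{Ste12}
T.~Steinke. Pseudorandomness for permutation branching programs without the group theory. ECCC TR12-083, 2012.

\end{thebibliography}

\end{document}
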